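\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}

\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}

\title{Almost polynomial diameter and mixing time for all generating sets
of the symmetric and alternating groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every connected Cayley graph of $S_n$ or $A_n$ has diameter at
most $n^{C\log\log n}$. Consequently, a symmetric random walk that gives
mass at least $\eta$ to each element of a generating set mixes in $\ell^2$,
in continuous time, by time $\eta^{-1}n^{C\log\log n}$. The previous
diameter bound, due to Helfgott and Seress, is
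$\exp(C(\log n)^4\log\log n)$, and the conjectured bound is $n^C$. The
proof does not use the classification of finite simple groups.
\end{abstract}

\section{Introduction}

The subject of this paper is the random walk on the symmetric group $S_n$,
or the alternating group $A_n$, driven by an arbitrary generating set.

For some particular generating sets the mixing time is known very
precisely. Diaconis and Shahshahani \cite{DS} treated random
transposition, and Saloff-Coste and Z\'u\~niga \cite{SCZ} gave sharp
$\ell^2$ estimates for this and several related walks. The comparison
method of \cite{DSC} transfers such estimates to any other walk, provided
that transpositions or $3$-cycles are short words in its generators. In
general, bounding the length of these words amounts to bounding the
diameter of the Cayley graph.

A long-standing conjecture, which is the alternating case of Babai's
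conjecture \cite{BS2}, asserts that this diameter is always polynomial in
$n$. It is known when some generator fixes more than two thirds of the
points \cite{BBS} or even $37\%$ of them \cite{BGH}, and for random
generators \cite{HSZ}. For arbitrary generators, Babai and Seress
\cite{BS1} proved the bound $\exp((1+o(1))\sqrt{n\log n})$. Helfgott and
Seress \cite{HS} reduced it to
$$n^{C(\log n)^3\log\log n},$$
which remains the best bound in the literature (see \cite{EMST}). Their
proof relies on the classification of finite simple groups; an attempt to
remove this dependence is made in \cite{Do}.

We use the following notation. If $S$ generates a finite group $G$, then
$|g|$ is the length of $g$ as a word in $S\cup S^{-1}$,
$B(r)=\{g:|g|\le r\}$ and $\diam(G,S)=\max_g|g|$. A probability measure
$q$ is symmetric if $q(g)=q(g^{-1})$. Its convolution powers are
$q^{(t)}$, and $h_t=e^{-t}\sum_m t^mq^{(m)}/m!$ is the law of the
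continuous time walk. With $u$ the uniform measure, we set
$d_2(p,u)^2=|G|\sum_g|p(g)-u(g)|^2$. All constants are absolute.

\begin{theo}\label{th-diam}
There is a constant $C$ such that, for $n\ge5$, $G=S_n$ or $A_n$, and every
generating set $S$ of $G$,
$$\diam(G,S)\le n^{C\log\log n}.$$
\end{theo}

\begin{theo}\label{th-mix}
There is a constant $C$ with the following property. Let $q$ be a symmetric
probability measure on $G=S_n$ or $A_n$, $n\ge5$, and let $\eta>0$ be such
that $\{g:q(g)\ge\eta\}$ generates $G$. For $c\ge0$ and
$t\ge\eta^{-1}n^{C\log\log n}(1+c)$, we have $d_2(h_t,u)\le e^{-c}$. If
$q(e)\ge\eta$, the same holds for $q^{(t)}$.
\end{theo}

These results fall short of the conjecture by the factor $\log\log n$ in
the exponent.

The proof follows the walk on $k$-tuples of cards as $k$ increases. In
Section \ref{sec-large} we show that once about $\log n$ cards are mixed,
the whole deck follows at a cost of $n^{O(\log\log n)}$. Mixing those first
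$\log n$ cards is a separate problem, because connectivity alone gives only
the bound $n^{O(k)}$ for $k$ cards. Section \ref{sec-small} shows that it
can be done cheaply if some short ball has $n^{C\log n}$ elements. Section
\ref{sec-slow} provides such a ball when $S$ is the generating set with the
\emph{smallest} spectral gap. This suffices, since a lower bound on that
gap applies to every generating set.

Each step builds on earlier ideas. Section \ref{sec-large} plays traces
against multiplicities, as in Sarnak and Xue \cite{SX}. Its result is a
random walk analogue of Wielandt's logarithmic bound on the degree of
transitivity of a permutation group (see \cite{Wi}), and permutations of a
tuple were already a source of growth in \cite{HS}. Section
\ref{sec-small} is a matrix version of Babai's splitting lemma \cite{Ba},
which was also used in \cite{Py,HS}. Section \ref{sec-slow} belongs to the
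harmonic approach to Gromov's theorem \cite{Kl,LM,ST,Oz}. It uses the
entropy bound on gradients of \cite{EK,BDKY} and the shrinking commutators
of the classical proofs of Jordan's theorem.

\section{Review and notation}

\subsection{Diameter and spectral gap}

Let $G$ act by left translation on the space $\ell^2_0(G)$ of real
functions with sum zero. For a generating set $S$, put
$$\gamma(S)=\min\Big\{\sum_{s\in S}\|sv-v\|^2:\ v\in\ell^2_0(G),\
\|v\|=1\Big\}>0.$$
The \emph{lazy walk} on $S$ is driven by
$\frac12\delta_e+\frac1{4|S|}\sum_{s\in S}(\delta_s+\delta_{s^{-1}})$, and
its spectral gap is $\gamma(S)/(4|S|)$. We have
\begin{equation}\label{eq-gap}
\sqrt{2/\gamma(S)}\ \le\ \diam(G,S)\ \le\ 1+4|S|\gamma(S)^{-1}\log|G|.
\end{equation}
The first inequality holds because $\|gv-v\|^2$ has mean $2$ over $G$. The
second holds because, by that time, the lazy walk charges every element.

The following observation is standard. If
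$g_i\notin\langle g_1,\dots,g_{i-1}\rangle$ for $1\le i\le m$, then
\begin{equation}\label{eq-cube}
\text{the $2^m$ products }g_1^{e_1}\cdots g_m^{e_m},\ e_i\in\{0,1\},
\text{ are distinct.}
\end{equation}
In particular, a minimal generating set has at most $\log_2|G|$ elements.

Besides Cheeger's inequality (see \cite{StF}), we quote two results.

\begin{theo}[Babai, Beals and Seress \cite{BBS}]\label{th-BBS}
If a generating set of $A_n$ contains an element $g\ne e$ that moves at
most $0.3n$ points, then the diameter is $O(n^8)$.
\end{theo}

\begin{theo}[Matrix Hoeffding inequality, {\cite[Theorem 1.3]{Tr}}]
\label{th-Hoef}
Let $X_1,\dots,X_L$ be independent copies of a random symmetric
$m\times m$ matrix $X$ with $0\le X\le4I$, and let $\tau>0$. Then
$L^{-1}\sum_iX_i\ge\E X-\tau I$ with probability at least
$1-me^{-L\tau^2/128}$.
\end{theo}

For matrices, $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ denote the
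operator, Hilbert--Schmidt and trace norms.

\subsection{Tuples and representation theory}

Let $\Omega=\{1,\dots,n\}$, and let $\Omega^{(k)}$ be the set of $k$-tuples
of distinct points.

\begin{defin}
A probability measure $\mu$ on $S_n$ is \emph{$k$-uniform with error
$\zeta$} if
$$\big|\,|\Omega^{(k)}|\,\mu\{g:gx=y\}-1\big|\le\zeta
\quad\text{for all }x,y\in\Omega^{(k)}.$$
When no error is mentioned, $\zeta=n^{-\log n}$.
\end{defin}

The facts on representations used here can be found in \cite{Sa}. For a
Young diagram $\nu\vdash k$, let $V_\nu$ be the irreducible representation
of $S_k$, with dimension $d_\nu$ and character $\chi_\nu$. Let $\ell(\nu)$
be the larger of the lengths of the first row and the first column. The
hook formula gives
\begin{equation}\label{eq-hook}
d_\nu\ge\Big(\frac{k}{2e\,\ell(\nu)}\Big)^k.
\end{equation}
If the first row has length $\ell$ and the other rows form a diagram
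$\bar\nu$ with $s\le\ell$ boxes, counting standard tableaux gives
\begin{equation}\label{eq-row}
\binom{\ell}{s}d_{\bar\nu}\le d_\nu\le\binom{\ell+s}{s}d_{\bar\nu}.
\end{equation}
(For the lower bound, put $1,\dots,s$ in the first row.)

Let $\mu$ be symmetric and let $K$ be its Markov operator on
$\ell^2(\Omega^{(k)})$. The group $S_k$ permutes the coordinates of tuples
and commutes with $K$. Hence
$\ell^2(\Omega^{(k)})=\bigoplus_{\nu\vdash k}V_\nu\otimes W_\nu$, with $K$
acting on the factors $W_\nu$. Set
$$\tau_t(\nu)=\Tr(K^{2t}|W_\nu)\ge0,\qquad
T_t(k)=\Tr K^{2t}=\sum_{\nu\vdash k}d_\nu\tau_t(\nu).$$
For $\sigma\in S_k$ and $g$ with law $\mu^{(2t)}$,
\begin{equation}\label{eq-twist}
\sum_{\nu\vdash k}\chi_\nu(\sigma)\tau_t(\nu)
=\E\,\#\{x\in\Omega^{(k)}:gx_i=x_{\sigma(i)}\text{ for all }i\}.
\end{equation}
The trace $T_t(k)$ is non-increasing in $t$. It satisfies
$$1\le T_t(k)\le T_t(k+1)\le nT_t(k),\qquad
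T_t(n)=n!\sum_g\mu^{(t)}(g)^2.$$

\begin{lem}\label{lem-basic}
\begin{itemize}
\item[(1)] If $\sigma\in S_k$ fixes the first $k-j$ indices and has $m$
cycles on the last $j$, then (\ref{eq-twist}) is at most
$\min\{T_t(k),\,n^mT_t(k-j)\}$.
\item[(2)] If $T_t(k)\le e^y$, then
$\sum_{d_\nu>e^{2y}}d_\nu\tau_{3t}(\nu)\le e^{-y}$.
\end{itemize}
\end{lem}

\begin{proof}
In (1), the first bound follows from $\chi_\nu(\sigma)\le d_\nu$. For the
second, the first $k-j$ coordinates of $x$ are fixed points of $g$, and the
coordinates along a cycle of $\sigma$ are determined by $g$ and any one of
them. In (2), each $\nu$ in the sum has $\tau_t(\nu)\le e^{-y}$, so
$\tau_{3t}(\nu)\le\tau_t(\nu)^3\le e^{-2y}\tau_t(\nu)$.
\end{proof}

From now on $n$ is assumed to be sufficiently large.

\section{Walks on long tuples}\label{sec-large}

\begin{theo}\label{th-large}
There are constants $C_0,C$ with the following property. If $\mu$ is
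symmetric and $\lceil C_0\log n\rceil$-uniform, then for some
$t\le n^{C\log\log n}$ the support of $\mu^{(t)}$ has at least $e^{-n}n!$
elements.
\end{theo}

The proof rests on two lemmas. In them $\delta\in(0,1)$ is a sufficiently
small constant, $c=\delta/1400$, and $C_0$ is sufficiently large in terms
of $\delta$. We write $k_0=\lceil C_0\log n\rceil$.

\begin{lem}\label{lem-A}
Let $k_0\le k\le n$. If $T_t(m)\le e^{4\delta m}$ for all $m\le k$, then
$T_{3t}(k)\le e^{\delta k}$.
\end{lem}

\begin{lem}\label{lem-B}
Let $k_0\le k\le n$, $x=k/\log n$ and $w=\lceil cx\log x\rceil$. If
$y\ge\delta k$ and $T_t(k)\le e^y$, then
$T_{3t}(k)\le e^{y/4}\,T_t(k-w)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{th-large}]
Set $\phi(k)=0$ for $k\le k_0$ and
$$\phi(k)=\frac2c\,\log n\,\log\log\frac{k}{\log n}\quad\text{for }k>k_0.$$
We show by induction on $i\ge0$ that
\begin{equation}\label{eq-front}
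\log T_{3^i}(k)\le\delta k\,2^{(\phi(k)-i)_+}\qquad(0\le k\le n).
\end{equation}
For $k\le k_0$ this holds for every $i$, by uniformity. For $i=0$ and
$k>k_0$ it follows from $T_1(k)\le n^k$.

Assume (\ref{eq-front}) for $i$ and let $k>k_0$. If $\phi(k)\le i+2$, then
Lemma \ref{lem-A} applies and gives (\ref{eq-front}) for $i+1$. Otherwise
put $y=\delta k2^{\phi(k)-i}>4\delta k$. The derivative
$\phi'(k)=2/(cx\log x)$ is decreasing, so either $k-w\le k_0$ or
$\phi(k-w)\le\phi(k)-2$. In both cases $\log T_{3^i}(k-w)\le y/4$. Lemma
\ref{lem-B} now gives $\log T_{3^{i+1}}(k)\le y/2$, as required.

Taking $t=3^{\lceil\phi(n)\rceil}\le n^{C\log\log n}$, we obtain
$n!\sum_g\mu^{(t)}(g)^2\le e^{n}$. The result follows from the
Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-A}]
Put $\theta=\delta/30$ and call $\nu\vdash k$ \emph{small} if
$d_\nu\le e^{8\delta k}$. We first check that small diagrams have
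$\ell(\nu)\ge k-\theta k$. If $\ell(\nu)\le k/8$, then (\ref{eq-hook})
gives $d_\nu\ge(4/e)^k$. If $k/8<\ell(\nu)<k-\theta k$, transpose if
necessary and keep only the first row and $\lceil\theta k\rceil$ other
boxes. Removing boxes does not increase the dimension, so (\ref{eq-row})
gives $d_\nu\ge(9\theta)^{-\theta k}$. Both bounds exceed $e^{8\delta k}$
when $\delta$ is small.

Let $\sigma$ be a cycle of odd length $L\in[0.9k-2,0.9k]$. Let $\nu$ be
small, with first row of length $k-s$, $s\le\theta k$. A hook of length $L$
must have its corner in the first row, and the hooks of that row have
distinct lengths. So the only rim hook of length $L$ consists of the last
$L$ boxes of the first row. By the Murnaghan--Nakayama rule,
$\chi_\nu(\sigma)$ is the dimension of the remaining diagram, and
(\ref{eq-row}) gives
$$\frac{\chi_\nu(\sigma)}{d_\nu}\ge\binom{k-s-L}{s}\Big/\binom ks
\ge20^{-s}\ge e^{-\delta k/10}.$$
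Since $\sigma$ is even, this also holds for the transpose of $\nu$.

By Lemma \ref{lem-basic}(2), the diagrams that are not small contribute at
most $1$ to $T_{3t}(k)$. Lemma \ref{lem-basic}(1) therefore yields
$$e^{-\delta k/10}(T_{3t}(k)-1)-1\le nT_t(k-L)\le ne^{4\delta(k/10+2)}.$$
Hence $T_{3t}(k)\le3ne^{\delta k/2+8\delta}\le e^{\delta k}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-B}]
Put $j=\lfloor\sqrt x\rfloor$. As $C_0$ is large, we have
$3\le j\le w\le2cx\log x\le k/4$ and $\log j\ge\frac13\log x$. If
$y\ge\frac1{10}k\log k$, then $n^w\le e^{y/4}$ and the lemma is immediate.
Assume the contrary and set
$$a=(4y/k+3)j\le\frac{7yj}{\delta k}.$$

Fix $m\in[k/2,k]$ and let $\nu\vdash m$ have $d_\nu\le e^{2y}$. By
(\ref{eq-hook}), $\ell=\ell(\nu)$ satisfies
$\ell\ge me^{-4y/k}/(2e)\ge2j$. For a set $J$ of $j$ indices, let $P_J$ be
the orthogonal projection of $V_\nu$ onto the vectors fixed by the
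alternating group of $J$. By Schur's lemma, the average of $P_J$ over all
$J$ is the scalar $\Tr P_J/d_\nu$. The space $V_\nu$ contains a unit vector
fixed by the alternating group of some set of $\ell$ indices. Testing the
average on this vector gives
$$\frac{\Tr P_J}{d_\nu}\ge\binom\ell j\Big/\binom mj
\ge\Big(\frac{\ell}{2m}\Big)^j\ge e^{-a}.$$

Let $\sigma$ be a uniform even permutation of the last $j$ indices. Then
$\E\chi_\nu(\sigma)=\Tr P_J\ge0$ for every $\nu$. By Lemma
\ref{lem-basic}(2), the diagrams with $d_\nu\le e^{2y}$ carry at least half
of $T_{3t}(m)$, so
$$\E\sum_{\nu\vdash m}\chi_\nu(\sigma)\tau_{3t}(\nu)
\ge\tfrac12e^{-a}T_{3t}(m).$$
The number $z$ of cycles of $\sigma$ on these $j$ indices satisfies
$\E j^z\le2\binom{2j-1}{j}\le4^j$. Thus $z>2a/\log j$ with probability at
most $4^je^{-2a}\le\frac14e^{-a}$. By Lemma \ref{lem-basic}(1),
$$\E\sum_{\nu\vdash m}\chi_\nu(\sigma)\tau_{3t}(\nu)
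\le n^{2a/\log j}\,T_{3t}(m-j)+\tfrac14e^{-a}T_{3t}(m).$$
Comparing the two bounds gives $T_{3t}(m)\le n^{4a/\log j}T_{3t}(m-j)$. We
apply this $\lceil w/j\rceil\le2w/j$ times, starting from $m=k$. The
logarithm of the accumulated factor is at most
$$\frac{8wa\log n}{j\log j}\le\frac{336\,c\,y}{\delta}\le\frac y4.
\qedhere$$
\end{proof}

\section{Walks on short tuples}\label{sec-small}

Norms and variances of functions on tuples are taken with respect to the
uniform probability measure. We write
$\mathcal E_\mu(f)=\sum_g\mu(g)\|gf-f\|^2$, and $\mathcal E_A$ when $\mu$
is the uniform measure $u_A$ on a set $A$.

\begin{theo}\label{th-small}
There are constants $C_1,C$ with the following property. Let
$4\le k\le n/100$ and let $\mu$ be $k$-uniform. Let $A\subset S_n$ have at
least $2n^{k+C_1\log n}$ elements, any two of which agree on at most $0.7n$
points. Then every function $f$ on $\Omega^{(k+1)}$ satisfies
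$$\Var f\le C\big(\mathcal E_\mu(f)+\mathcal E_A(f)\big).$$
\end{theo}

The essential case is $k=4$, which we state in the following form.

\begin{lem}\label{lem-five}
There are constants $C_1,C$ with the following property. Let $\mu$ be
$4$-uniform with error $3n^{-\log n}$. Let $A\subset S_n$ have at least
$n^{C_1\log n}$ elements, any two of which agree on at most $3n/4$ points.
If $a,a'$ are independent and uniform in $A$, then every $f$ on
$\Omega^{(5)}$ satisfies
$$\Var f\le C\big(\mathcal E_\mu(f)+\E\|af-a'f\|^2\big).$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{th-small}]
For $Z\in\Omega^{(k-4)}$, let $f_Z=f(Z,\cdot)$, a function on $5$-tuples
from $\Omega\setminus Z$, and let $\bar f(Z)$ be its mean. Then
$\Var f=\Var\bar f+\E_Z\Var f_Z$. By uniformity,
$\Var\bar f\le\mathcal E_\mu(\bar f)\le\mathcal E_\mu(f)$.

Fix $Z$. Let $g,g'$ have law $\mu$, satisfy $gZ=g'Z$, and be conditionally
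independent given this tuple. The law $\mu_Z$ of $g'^{-1}g$ is $4$-uniform
on $\Omega\setminus Z$ with error $3n^{-\log n}$, and
$$\mathcal E_{\mu_Z}(f_Z)=\E\|gf_Z-g'f_Z\|^2\le4\,\E\|gf_Z-f_{gZ}\|^2.$$
Next, split $A$ into classes according to the value of $aZ$. The classes
with at least $n^{C_1\log n}$ elements cover at least half of $A$. After a
left translation, each of them is a set of permutations of
$\Omega\setminus Z$ to which Lemma \ref{lem-five} applies. Averaging over
these classes in proportion to their size, we get
$$\Var f_Z\le C\big(4\,\E\|gf_Z-f_{gZ}\|^2+8\,\E\|af_Z-f_{aZ}\|^2\big),$$
with $a$ uniform in $A$. The average of the right-hand side over $Z$ is
$C(4\mathcal E_\mu(f)+8\mathcal E_A(f))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-five}]
Let $\epsilon>0$ be a small constant; implied constants do not depend on
it. Every quantity below is polynomially bounded in $n$. An expectation
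that involves a $\mu$-random permutation only through the images of four
points at a time can therefore be computed with a uniform permutation, up
to an error $n^{O(1)-\log n}$. We omit these errors.

Suppose the inequality fails for a constant $C$ that is large in terms of
$\epsilon$. By Cheeger's inequality there is $\Gamma\subset\Omega^{(5)}$
with $0<|\Gamma|\le\frac12|\Omega^{(5)}|$ and
$$\E|g\Gamma\triangle\Gamma|+\E|a\Gamma\triangle a'\Gamma|
\le\epsilon^2|\Gamma|,$$
where $g$ has law $\mu$. Replacing $A$ by $a'^{-1}A$ for a suitable $a'$,
we may assume $\E|a\Gamma\triangle\Gamma|\le\epsilon^2|\Gamma|$.

\smallskip\noindent{\bf Step 1: making $\Gamma$ regular.}
Put $d=|\Gamma|/|\Omega^{(4)}|\le n/2$. For $z\in\Omega^4$, let $D_j(z)$
count the members of $\Gamma$ that give $z$ when coordinate $j$ is deleted.
The average of $gD_j$ equals $d$ on $\Omega^{(4)}$, so
$\sum_{z\in\Omega^{(4)}}|D_j(z)-d|=O(\epsilon^2|\Gamma|)$. Remove from
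$\Gamma$ every tuple counted by some $D_j(z)>2d$. This removes
$O(\epsilon^2|\Gamma|)$ tuples. Keeping the same notation and the same $d$,
we now have, for $z$ uniform in $\Omega^4$,
\begin{equation}\label{eq-deg}
0\le D_j\le2d,\qquad\E_z|D_j(z)-d|=O(\epsilon^2d).
\end{equation}
As $\Gamma$ is not empty, $d\ge1/2$.

Consider maps $F$ from $\Omega^4$ to the vectors of sum zero in
$\mathbb R^n$. Give them the norm $\|F\|^2=\E_z|F(z)|^2$ and the action
$(gF)(gz)=g(F(z))$. The map we need is
$$F(z)_i=d^{-1/2}\big(\mathbf 1_\Gamma(z,i)-D_5(z)/n\big).$$
We have $|F(z)|^2=D_5(z)(1-D_5(z)/n)/d\le2$, so (\ref{eq-deg}) gives
$0.4\le\|F\|^2\le1$. Moreover
\begin{equation}\label{eq-Finv}
\E\|gF-F\|^2+\E\|aF-F\|^2=O(\epsilon^2).
\end{equation}

\smallskip\noindent{\bf Step 2: matrices attached to six points.}
For two such maps and $z\in\Omega^6$, define the $n\times n$ matrix
$$\Psi(F_1,F_2;z)_{xy}=\big\langle F_1(z_1,z_2,x,y),\,
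F_2(z_3,z_4,z_5,z_6)\big\rangle.$$
It is bilinear in $F_1,F_2$, and
$g\Psi(F_1,F_2;z)g^{-1}=\Psi(gF_1,gF_2;gz)$.

From now on $z$ is uniform in $\Omega^6$, the permutations $h,h',h''$ have
law $\mu$, and these and $a$ are all independent. The second moment matrix
of $hF$ at a uniform $4$-tuple is $\|F\|^2/(n-1)$ times the projection onto
the vectors of sum zero. Hence, for fixed $F_1$ and $g$,
\begin{equation}\label{eq-iso}
\E\|\Psi(F_1,ghF;z)\|_2^2=\E\|\Psi(ghF,F_1;z)\|_2^2\le2n\|F_1\|^2.
\end{equation}

Let $\widehat\Psi$ be obtained from $\Psi$ by replacing each singular value
$s$ by $\min(s,1)$. This is the nearest point projection onto the convex
set $\{X:\|X\|\le1\}$. It is therefore $1$-Lipschitz for $\|\cdot\|_2$, and
it commutes with conjugation by permutations. Let $J$ be the all-ones
matrix, and let $X^\circ$ be the component of $X$ orthogonal to $I$ and
$J$. The following estimate is proved below.

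\begin{lem}\label{lem-flat}
There is a constant $c_1>0$ such that, for small $\epsilon$,
$$\E\|\widehat\Psi(F,h'F;z)^\circ\|_2^2\ge c_1n.$$
\end{lem}

Put $\Theta=\widehat\Psi(hF,hh'F;z)$. By bilinearity,
\begin{align*}
&\Psi(ahF,ahh'F;az)-\Psi(h''F,F;az)\\
&\qquad=\Psi(ahF-h''F,\,ahh'F;az)+\Psi(h''F,\,ahh'F-F;az).
\end{align*}
Apply (\ref{eq-iso}) using the randomness of $h'$ in the first term and of
$h''$ in the second. With (\ref{eq-Finv}), this gives
\begin{equation}\label{eq-pred}
\E\big\|a\Theta a^{-1}-\widehat\Psi(h''F,F;az)\big\|_2^2=O(\epsilon^2n).
\end{equation}
Thus $a\Theta a^{-1}$ is nearly determined by the values of $a$ at six
points.

\smallskip\noindent{\bf Step 3: few permutations commute with these
matrices.}
Let $g$ be a permutation with $f_0\le3n/4$ fixed points. Under conjugation,
the orthogonal complement of $I$ and $J$ is a sum of irreducible
representations of types $(n-1,1)$, $(n-2,2)$ and $(n-2,1,1)$. Their
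character ratios at $g$ are $f_0/n+O(1/n)$ or $(f_0/n)^2+O(1/n)$, hence at
most $0.8$. Since $\Theta$ has the law of
$h\widehat\Psi(F,h'F;z)h^{-1}$, Schur's lemma and Lemma \ref{lem-flat} give
$$\E\|g\Theta-\Theta g\|_2^2\ge0.4c_1n.$$

Take $L=\lceil C_2\log n\rceil$ independent copies of $(h,h',h'',z)$, with
associated matrices $\Theta_1,\dots,\Theta_L$. The quadratic form
$Y\mapsto\|Y\Theta-\Theta Y\|_2^2$ is at most $4\|Y\|_2^2$, and it is
defined on a space of dimension $n^2$. If $C_2$ is large in terms of $c_1$,
Theorem \ref{th-Hoef} shows that, with probability at least $3/4$,
\begin{equation}\label{eq-split}
\frac1L\sum_{l=1}^L\|g\Theta_l-\Theta_lg\|_2^2\ge0.2c_1n
\end{equation}
simultaneously for all $g$ with at most $3n/4$ fixed points.

By Markov's inequality we can fix the copies so that (\ref{eq-split}) holds
and, for at least half of the elements $a\in A$, the average over $l$ of
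the squared norm in (\ref{eq-pred}) is $O(\epsilon^2n)$. Choose $C_1$ so
that $|A|>2n^{6L}$. Then two distinct such elements $a,a'$ agree on all $L$
copies of $z$. For $g=a'^{-1}a$, the left-hand side of (\ref{eq-split}) is
$O(\epsilon^2n)$. This is a contradiction when $\epsilon$ is small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-flat}]
Write $p=(z_1,z_2)$ and $w=(h'F)(z_3,\dots,z_6)$. Let $M_i$ be the matrix
$(F(p,x,y)_i)_{x,y}$, so that
$$\Psi:=\Psi(F,h'F;z)=\sum_iw_iM_i.$$
We have $\sum_iM_i=0$. Also $\|M_i\|\le4\sqrt d$, because $\sqrt dM_i$ is a
difference of two nonnegative matrices with row and column sums at most
$2d$. We will bound the fourth moment of a compression of $\Psi$.

Let $C_p=n^{-1}\sum_iM_iM_i^T$. It is positive semidefinite, and
$\E_p\Tr C_p=n\|F\|^2$. Let $C_p^g$ be the same matrix formed from $gF$.
The inequality
$\|XX^T-YY^T\|_1\le(\|X\|_2+\|Y\|_2)\|X-Y\|_2$ gives
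$\E_p\|C_p^g-C_p\|_1\le2n\|gF-F\|$. The $\mu$-average $\bar C_p$ of
$C_p^g$ therefore satisfies
$$\E_p\|\bar C_p-C_p\|_1=O(\epsilon n).$$

An entry of $C_p^g$ involves $g$ at only four points, so $\bar C_p$ is also
the average over $S_n$. It vanishes if $z_1=z_2$. Otherwise it is supported
on $\Omega\setminus p$ and commutes with all permutations of that set. It
has one eigenvalue of multiplicity $n-3$, which is at most $2$ in view of
the trace, and one eigenvalue corresponding to the constants. By
(\ref{eq-deg}),
$$\langle\mathbf 1,C_p\mathbf 1\rangle
=\frac1n\sum_y\Big|\sum_xF(p,x,y)\Big|^2
\le\frac1{nd}\sum_{y,i}\big(D_3(p,y,i)-d\big)^2$$
has mean $O(\epsilon^2nd)$. So the latter eigenvalue is $O(\epsilon^2n)$.
It follows that $\E_p\Tr(C_p-2I)_+=O(\epsilon n)$. If $P$ is the spectral
projection of $C_p$ for the interval $[0,4]$, then
$\E_p\Tr(C_p(I-P))=O(\epsilon n)$.

Define $P'$ in the same way from $n^{-1}\sum_iM_i^TM_i$, and put
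$E_i=PM_iP'$. Then $\sum_iE_i=0$, $\|E_i\|\le4\sqrt d$, and
$$\sum_iE_iE_i^T\le4nI,\qquad\sum_iE_i^TE_i\le4nI,\qquad
\E_p\sum_i\|E_i\|_2^2\ge0.3n^2.$$
The vector $w$ is independent of $p$. Hence $X=P\Psi P'=\sum_iw_iE_i$
satisfies
$$\E\|X\|_2^2=\frac{\|F\|^2}{n-1}\,\E_p\sum_i\|E_i\|_2^2\ge0.1n.$$

The fourth moments of $w$ are those of an exchangeable vector with
$\sum w_i=0$, $\sum w_i^2\le2$ and $\sum w_i^4\le2/d$. Thus
$\E w_1^4\le2/(nd)$ and $\E w_1^2w_2^2=O(n^{-2})$. The relation
$\sum w_i=0$ shows that the other mixed fourth moments are also
$O(n^{-2})$. Expand $\E w_iw_jw_kw_l$ in the indicators of the events that
$(i,j,k,l)$ is constant on the blocks of a given partition. The three
pairings have coefficients $O(n^{-2})$, and the partition with one block
has coefficient $O(1/(nd))$. Insert this expansion in
$$\E\Tr\big((XX^T)^2\big)
=\E_p\sum_{i,j,k,l}\E[w_iw_jw_kw_l]\,\Tr(E_iE_j^TE_kE_l^T).$$
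Partitions with a singleton contribute zero, since $\sum_iE_i=0$. For each
pairing, the sum of traces has absolute value at most $16n^3$; for the
crossing pairing use $|\Tr((E_iE_j^T)^2)|\le\|E_iE_j^T\|_2^2$. For one
block, the sum is at most $\sum_i\|E_i\|^2\|E_i\|_2^2\le64dn^2$. Hence
$\E\Tr((XX^T)^2)=O(n)$.

For $s\ge0$ and $0<\theta\le1$ we have
$s\min(s,1)\ge\theta s^2-\theta^3s^4$. The singular values of $\Psi$
dominate those of $X$. A small constant $\theta$ therefore gives
$\E\langle\widehat\Psi,\Psi\rangle\ge c'n$ for some constant $c'>0$.

Finally, write $\widehat\Psi-\widehat\Psi^\circ=\beta I+\beta'J/n$. This
matrix is an average of conjugates of $\widehat\Psi$, so it has norm at
most $1$ and $|\beta'|\le2$. As $\Psi$ has zero diagonal,
$$\langle\widehat\Psi,\Psi\rangle
\le\big(\|\widehat\Psi^\circ\|_2+2\big)\|\Psi\|_2.$$
By (\ref{eq-iso}), $\E\|\Psi\|_2^2\le2n$, and the Cauchy--Schwarz
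inequality completes the proof.
\end{proof}

\section{The slowest generating set}\label{sec-slow}

\subsection{Volume growth}

Let $G$ be a nonabelian finite simple group, and let $\gamma_*$ be the
minimum of $\gamma(S)$ over its generating sets. Removing a generator
cannot increase $\gamma$, so this minimum is attained at a minimal
generating set $S$. We fix such a set.

\begin{theo}\label{th-growth}
There is a constant $c>0$ such that, for every integer $r$ with
$16\le r\le\gamma_*^{-1/2}$,
$$\log|B(r)|\ge c\Big(\frac{\log r}{\log\log r}\Big)^2.$$
\end{theo}

\begin{proof}
Let $v$ attain the minimum defining $\gamma(S)$, and put
$b(g)=\gamma_*^{-1/2}(gv-v)$. Then $b(gh)=b(g)+gb(h)$ and
$\|b(g)\|\le|g|$. By the choice of $S$,
\begin{equation}\label{eq-extremal}
\sum_{g\in S'}\|b(g)\|^2\ge1\quad\text{for every generating set }S'.
\end{equation}
Let $r$ be the least counterexample to the theorem. We will construct a
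generating set that violates (\ref{eq-extremal}).

Write $\rho=\log r$ and $V=\log|B(r)|<c(\rho/\log\rho)^2$. By
(\ref{eq-gap}), $r\le\diam(G,S)$, so $V\ge\rho$. Hence $\rho>1/c$, and we
may take $\rho$ as large as we wish.

Put $\kappa=\lceil\rho^2\rceil$. Since $2^\kappa>|B(r)|$, (\ref{eq-cube})
shows that $|S|<\kappa$. It also shows the following.
\begin{itemize}
\item[($*$)] If $g\ne e$ and $|g|\le\sqrt r$, then $G$ is generated by at
most $\kappa$ conjugates $hgh^{-1}$ with $|h|\le\kappa$.
\end{itemize}
Indeed, start with $g$. As long as the conjugates chosen so far generate a
proper subgroup, that subgroup is not normal. So we can enlarge it by
conjugating one of them by an element of $S$. By (\ref{eq-cube}), this
stops in fewer than $\kappa$ steps.

Set $\epsilon=\exp(-\rho/(27\log\rho))$. We need the following lemma, whose
proof comes afterwards.

\begin{lem}\label{lem-proj}
There is an orthogonal projection $P$ on $\ell^2_0(G)$, of rank at most
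$10^5V/\rho$, such that $\|sP-Ps\|\le\epsilon$ and
$\|(I-P)b(s)\|\le\epsilon$ for all $s\in S\cup S^{-1}$.
\end{lem}

Put $\ell=\lfloor\epsilon^{-1/4}\rfloor$ and $L=\rho^3\ell\le\sqrt r$. For
$|g|\le L$, telescoping gives $\|gP-Pg\|\le L\epsilon$ and
$\|(I-P)b(g)\|\le L^2\epsilon$. Let $\theta(g)=\|(g-I)P\|$ and
$[g,h]=(hg)^{-1}gh$. Using
$$gh-hg=(g-I)(h-I)-(h-I)(g-I),$$
we obtain, for $|g|,|h|\le L$,
\begin{align}
\theta(hgh^{-1})&\le\theta(g)+2L\epsilon,\label{eq-c1}\\
\theta([g,h])&\le2\theta(g)\theta(h)+4L\epsilon,\label{eq-c2}\\
\|b([g,h])\|&\le L\big(\theta(g)+\theta(h)\big)+4L^2\epsilon.\label{eq-c3}
\end{align}

By the minimality of $r$, we have
$\log|B(\ell)|\ge c\rho^2/(110^2\log^4\rho)$. On the other hand, the
contractions on the range of $P$ can be covered by at most
$$\exp\big(O((V/\rho)^2)\big)\le\exp\big(O(c^2\rho^2/\log^4\rho)\big)$$
sets of diameter $1/100$ in operator norm. If $c$ is small, two distinct
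$g,g'\in B(\ell)$ therefore satisfy $\|P(g-g')P\|\le1/100$. The element
$g_0=g'^{-1}g\ne e$ has $|g_0|\le2\ell$ and $\theta(g_0)\le1/50$.

Given $g_i\ne e$, two of the conjugates supplied by ($*$) fail to commute,
because $G$ is nonabelian. Let $g_{i+1}$ be their commutator. Then
$|g_{i+1}|\le4|g_i|+8\kappa$. We continue up to $g_{j+1}$, where
$j=\lceil\log_2\rho\rceil$; all lengths that occur are at most $L$. By
(\ref{eq-c1}) and (\ref{eq-c2}),
$$\theta(g_{i+1})\le\max\{8\theta(g_i)^2,\,10L\epsilon\},$$
so $\theta(g_j)\le10L\epsilon$.

Apply ($*$) to $g_{j+1}$. Each of the resulting generators is a commutator
of two conjugates of $g_j$ by elements of length at most $2\kappa$. By
(\ref{eq-c1}) and (\ref{eq-c3}), its image under $b$ has norm at most
$28L^2\epsilon$. Since
$\kappa(28L^2\epsilon)^2=O(\rho^{14}\epsilon)<1$, this contradicts
(\ref{eq-extremal}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-proj}]
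Let $X_t=\xi_1\cdots\xi_t$ be the lazy walk on $S$, and let $\xi$ denote
one step. We have $\E\xi v=\lambda v$ with $\lambda=1-\gamma_*/(4|S|)$, and
$\lambda^{2t}\ge1/2$ for $t\le r$. Let $H(t)$ be the entropy of $X_t$, so
that $H(r)\le V$. The increment $\Delta(t)=H(t+1)-H(t)$ is the mutual
information of $\xi_1$ and $X_{t+1}$, and is therefore non-increasing.

For operators on $\ell^2_0(G)$, define
$$\mathcal TM=\E\,\xi M\xi^{-1},\qquad Q=\E\,b(\xi)b(\xi)^T,\qquad
M_t=\frac1t\sum_{i\ge0}\Big(1-\frac1t\Big)^i\mathcal T^iQ.$$
The operators $Q$ and $M_t$ are positive semidefinite with trace at most
$1$, and
\begin{equation}\label{eq-res}
(t-1)(\mathcal TM_t-M_t)=M_t-Q.
\end{equation}
For $\eta>0$, set $R=(M_t+\eta I)^{-1}$ and $N_t(\eta)=\Tr(RM_t)$. This is
a smoothed count of the eigenvalues of $M_t$ above $\eta$. Let $N=2^a-1$ be
the least number of this form with $N\ge2\cdot10^4V/\rho$. Then
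$2N\le10^5V/\rho$ and $a\le2\log\rho$. Put $\eta_0=\epsilon^3$. Our main
task is to show that
\begin{equation}\label{eq-goal}
N_t(\eta_0)\le N\quad\text{for some integer }t\in[\sqrt r,r/2].
\end{equation}
All times $t$ below lie in this range.

\smallskip\noindent{\bf Step 1: $M_t$ is nearly invariant.}
The positive operator $Y_g=R^{1/2}gR^{-1}g^{-1}R^{1/2}$ has determinant
$1$. Summing over its eigenvalues $y$, we get
$$\psi(g):=\Tr\big(R(gM_tg^{-1}-M_t)\big)=\Tr(Y_g-I)
=\sum(y-1-\log y)\ge0.$$
Since $y\le2+2(y-1-\log y)$, we have $\|Y_g\|\le2+2\psi(g)$. Equivalently,
\begin{equation}\label{eq-rel}
gR^{-1}g^{-1}\le(2+2\psi(g))R^{-1},\qquad g^{-1}Rg\le(2+2\psi(g))R.
\end{equation}
By (\ref{eq-res}), $\mathcal TM_t\le\frac t{t-1}M_t$ and
$(t-1)\E\psi(\xi)=N_t(\eta)-\Tr(RQ)$. Hence
\begin{equation}\label{eq-psi}
\Tr(RQ)\le N_t(\eta),\qquad
\E\psi(X_i)\le\Big(\Big(\frac t{t-1}\Big)^i-1\Big)N_t(\eta).
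\end{equation}

\smallskip\noindent{\bf Step 2: an entropy bound.}
We claim that
\begin{equation}\label{eq-Fisher}
\Tr(RQ)\le600\,t\Delta(t)\quad\text{whenever }N_t(\eta)=N.
\end{equation}
For $s$ in the support of $\xi$, let $p_s$ be the law of $sX_t$, and put
$\delta_s=\sum(\sqrt{p_s}-\sqrt{p_e})^2$. The mean relative entropy of
$p_\xi$ with respect to the law of $X_{t+1}$ is $\Delta(t)$. Relative
entropy dominates the squared Hellinger distance, and $\xi=e$ with
probability $1/2$. The triangle inequality thus gives
$\E\delta_\xi\le6\Delta(t)$. In particular,
$\delta_s\le24|S|V/t\le1/2$.

For any function $f$ on $G$, it follows that
$$\big(p_s(f)-p_e(f)\big)^2\le4\delta_s\big(\Var_{p_s}f+\Var_{p_e}f\big).$$
To see this, center $f$ at the midpoint of its two means, factor $p_s-p_e$
as a difference of squares, and apply the Cauchy--Schwarz inequality.

Take $f(g)=\gamma_*^{-1/2}\langle w,gv\rangle$. The difference of the means
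is $\lambda^t\langle w,b(s)\rangle$. The martingale decomposition
$$X_tv-\lambda^tv=\sum_{i=1}^t\lambda^{t-i}X_{i-1}(\xi_iv-\lambda v)$$
shows that the covariance of $\gamma_*^{-1/2}X_tv$ is at most
$\sum_{i<t}\mathcal T^iQ\le etM_t\le etR^{-1}$. By (\ref{eq-psi}),
$\psi(s)\le4|S|N/(t-1)\le1/2$, so (\ref{eq-rel}) gives
$sR^{-1}s^{-1}\le3R^{-1}$. Altogether,
$$\langle w,b(s)\rangle^2\le32e\,t\delta_s\langle w,R^{-1}w\rangle.$$
Choosing $w=Rb(s)$ and averaging over $s=\xi$ proves (\ref{eq-Fisher}).

\smallskip\noindent{\bf Step 3: comparing scales.}
Suppose that $N_t(\eta)=N$ and $t=(N+1)t'$. If $i$ has the geometric law
used to define $M_{t'}$, then the mean of $(t/(t-1))^i-1$ is
$(t'-1)/(t-t')\le1/N$. By (\ref{eq-rel}), (\ref{eq-psi}) and
(\ref{eq-Fisher}),
$$\Tr(RM_{t'})\le4\Tr(RQ)\le2400\,t\Delta(t).$$
Define $\Phi_t(\eta)=\log\det(I+M_t/\eta)+N\log\eta$. Its derivative with
respect to $\log\eta$ is $N-N_t(\eta)$, so it is minimal where
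$N_t(\eta)=N$. At that point, the concavity of $\log\det$ gives
$\Phi_{t'}(\eta)-\Phi_t(\eta)\le\Tr(R(M_{t'}-M_t))$. Therefore
\begin{equation}\label{eq-scale}
\inf\Phi_{t'}\le\inf\Phi_t+2400\,t\Delta(t)-N.
\end{equation}

Assume that (\ref{eq-goal}) fails. Then for every $t$ in the range, the
equation $N_t(\eta)=N$ has a solution $\eta>\eta_0$, and
$$N\log\eta_0\le\inf\Phi_t\le\Phi_t(1)\le1.$$
Because $\Delta$ is non-increasing, the sum of $2^j\Delta(2^j)$ over
$2^j\in[\sqrt r,r/2]$ is at most $2V$. Restrict $j$ to a residue class
modulo $a$ on which this sum is at most $2V/a$. This gives times
$t_i=(N+1)^it_0$, $0\le i\le m$, with $m\ge\rho/(2a)$. Summing
(\ref{eq-scale}) over them yields
$$N\log\eta_0\le1+\frac{4800V}{a}-mN\le1-\frac{mN}2.$$
Hence $\log\eta_0\le1-\rho/(8\log\rho)$. But
$\log\eta_0=-\rho/(9\log\rho)$ and $\rho$ is large. This contradiction
proves (\ref{eq-goal}).

\smallskip\noindent{\bf Step 4: the projection.}
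Take $t$ as in (\ref{eq-goal}) and $\eta=\eta_0$. At most $2N$ eigenvalues
of $M_t$ are $\ge\eta_0$. So $[\eta_0,2\eta_0]$ contains an open interval
of length $\eta_0/(2N+1)$ that is free of eigenvalues. Let $P$ be the
spectral projection for the eigenvalues above this interval. Its rank is at
most $2N$, and $I-P\le3\eta_0R$. By (\ref{eq-psi}),
$$\|(I-P)b(s)\|^2\le12|S|\eta_0N\le\epsilon^2.$$
By (\ref{eq-res}),
$$\E\|\xi M_t-M_t\xi\|_2^2=2\langle M_t,M_t-\mathcal TM_t\rangle
\le\frac2{t-1}.$$
Comparing matrix entries in an eigenbasis of $M_t$, and using
$t\ge e^{\rho/2}$, we obtain
$$\|sP-Ps\|_2\le\frac{2N+1}{\eta_0}\,\|sM_t-M_ts\|_2
\le\frac{2N+1}{\eta_0}\sqrt{\frac{8|S|}{t-1}}\le\epsilon.\qedhere$$
\end{proof}

\subsection{Diameter and mixing time}

\begin{proof}[Proof of Theorem \ref{th-diam}]
If a set generates $S_n$, then by Schreier's lemma the even permutations of
length at most $3$ generate $A_n$. So it suffices to treat $G=A_n$ with $n$
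large. Every generating set contains one of size at most $\log_2|G|$. By
(\ref{eq-gap}), it is therefore enough to prove that
$\gamma_*\ge n^{-O(\log\log n)}$.

Let $S$ be the slowest generating set fixed above. Put
$k_0=\lceil C_0\log n\rceil$ and $r=\lceil n^{C_3\log\log n}\rceil$, with
$C_3$ large. We may assume that $r\le\gamma_*^{-1/2}$. Theorem
\ref{th-growth} then shows that $A=B(r)$ satisfies
$$|A|\ge2n^{k_0+C_1\log n}.$$
We claim that some $g\ne e$ of length $n^{O(\log\log n)}$ moves at most
$0.3n$ points. Given the claim, Theorem \ref{th-BBS} applied to
$S\cup\{g\}$ gives $\diam(G,S)\le n^{O(\log\log n)}$, and (\ref{eq-gap})
gives the required bound on $\gamma_*$.

The claim is clear if two elements of $A$ agree on more than $0.7n$ points,
so assume that this does not happen. The lazy walk on $S$ is irreducible on
$\Omega^{(4)}$, and its nonzero transition probabilities are at least
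$n^{-O(1)}$. Its spectral gap there is thus at least $n^{-O(1)}$. Hence
$B(r)$ supports a symmetric $4$-uniform measure $\mu_4$.

Suppose that $\mu_k$ is symmetric and $k$-uniform, with $4\le k<k_0$. By
Theorem \ref{th-small}, the measure
$\frac12\delta_e+\frac14\mu_k+\frac14u_A$ has spectral gap bounded below on
$\Omega^{(k+1)}$. A convolution power $\mu_{k+1}$ of order $O(\log^2n)$ is
therefore $(k+1)$-uniform. By induction, $\mu_{k_0}$ is supported in a ball
of radius
$$r\,\big(O(\log^2n)\big)^{k_0}=n^{O(\log\log n)}.$$
By Theorem \ref{th-large}, a ball of radius $n^{O(\log\log n)}$ has at
least $e^{-n}n!>n!/\lfloor0.3n\rfloor!$ elements. Two of them agree on the
first $\lceil0.7n\rceil$ points, and their quotient proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th-mix}]
Let $S=\{g:q(g)\ge\eta\}$ and $D=\diam(G,S)$. By (\ref{eq-gap}), the
spectral gap of $q$ is at least $\eta\gamma(S)/2\ge\eta/D^2$. Hence
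$$d_2(h_t,u)\le\sqrt{n!}\;e^{-t\eta/D^2}.$$
If $q(e)\ge\eta$, every eigenvalue is at least $-1+2\eta$, so the same
bound holds for $q^{(t)}$. Theorem \ref{th-diam} completes the proof.
\end{proof}

\begin{rem}
The factor $\log\log n$ enters three times: in $\phi(n)$ in Section
\ref{sec-large}, in the repeated use of Theorem \ref{th-small}, and through
the denominator in Theorem \ref{th-growth}. A polynomial bound by this
method would require an improvement at all three places.
\end{rem}

\begin{thebibliography}{00}

\bibitem{Ba} Babai, L. {\em On the order of doubly transitive permutation
groups.} Invent. Math. 65 (1982), 473--484.

\bibitem{BBS} Babai, L., Beals, R. and Seress, \'A. {\em On the diameter of
the symmetric group: polynomial bounds.} Proceedings of the Fifteenth
Annual ACM-SIAM Symposium on Discrete Algorithms (2004), 1108--1112.

\bibitem{BS1} Babai, L. and Seress, \'A. {\em On the diameter of Cayley
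graphs of the symmetric group.} J. Combin. Theory Ser. A 49 (1988),
175--179.

\bibitem{BS2} Babai, L. and Seress, \'A. {\em On the diameter of
permutation groups.} European J. Combin. 13 (1992), 231--243.

\bibitem{BGH} Bamberg, J., Gill, N., Hayes, T., Helfgott, H., Seress, \'A.
and Spiga, P. {\em Bounds on the diameter of Cayley graphs of the symmetric
group.} J. Algebraic Combin. 40 (2014), 1--22.

\bibitem{BDKY} Benjamini, I., Duminil-Copin, H., Kozma, G. and Yadin, A.
{\em Disorder, entropy and harmonic functions.} Ann. Probab. 43 (2015),
2332--2373.

\bibitem{DSC} Diaconis, P. and Saloff-Coste, L. {\em Comparison techniques
for random walk on finite groups.} Ann. Probab. 21 (1993), 2131--2156.

\bibitem{DS} Diaconis, P. and Shahshahani, M. {\em Generating a random
permutation with random transpositions.} Z. Wahrsch. Verw. Gebiete 57
(1981), 159--179.

\bibitem{Do} Dona, D. {\em Towards a CFSG-free diameter bound for
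$\mathrm{Alt}(n)$.} arXiv:1810.02710.

\bibitem{EMST} Eberhard, S., Maini, E., Sabatini, L. and Tracey, G. {\em
Diameter bounds for arbitrary finite groups and applications.}
arXiv:2604.15303.

\bibitem{EK} Erschler, A. and Karlsson, A. {\em Homomorphisms to
$\mathbb R$ constructed from random walks.} Ann. Inst. Fourier 60 (2010),
2095--2113.

\bibitem{HS} Helfgott, H. and Seress, \'A. {\em On the diameter of
permutation groups.} Ann. of Math. 179 (2014), 611--658.

\bibitem{HSZ} Helfgott, H., Seress, \'A. and Zuk, A. {\em Random generators
of the symmetric group: diameter, mixing time and spectral gap.} J. Algebra
421 (2015), 349--368.

\bibitem{Kl} Kleiner, B. {\em A new proof of Gromov's theorem on groups of
polynomial growth.} J. Amer. Math. Soc. 23 (2010), 815--829.

\bibitem{LM} Lee, J. R. and Makarychev, Y. {\em Eigenvalue multiplicity and
volume growth.} arXiv:0806.1745.

\bibitem{Oz} Ozawa, N. {\em A functional analysis proof of Gromov's
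polynomial growth theorem.} Ann. Sci. \'Ec. Norm. Sup\'er. 51 (2018),
549--556.

\bibitem{Py} Pyber, L. {\em On the orders of doubly transitive permutation
groups, elementary estimates.} J. Combin. Theory Ser. A 62 (1993),
361--366.

\bibitem{Sa} Sagan, B. {\em The Symmetric Group.} Second edition, Springer,
New York, 2001.

\bibitem{StF} Saloff-Coste, L. {\em Lectures on finite Markov chains.}
Lecture Notes in Math. 1665, Springer, Berlin, 1997, 301--413.

\bibitem{SCZ} Saloff-Coste, L. and Z\'u\~niga, J. {\em Refined estimates
for some basic random walks on the symmetric and alternating groups.} ALEA
Lat. Am. J. Probab. Math. Stat. 4 (2008), 359--392.

\bibitem{SX} Sarnak, P. and Xue, X. {\em Bounds for multiplicities of
automorphic representations.} Duke Math. J. 64 (1991), 207--227.

\bibitem{ST} Shalom, Y. and Tao, T. {\em A finitary version of Gromov's
polynomial growth theorem.} Geom. Funct. Anal. 20 (2010), 1502--1547.

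\bibitem{Tr} Tropp, J. {\em User-friendly tail bounds for sums of random
matrices.} Found. Comput. Math. 12 (2012), 389--434.

\bibitem{Wi} Wielandt, H. {\em Finite Permutation Groups.} Academic Press,
New York, 1964.

\end{thebibliography}
\end{document}
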